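# On the Hardness of Approximating Sparse Parities within Any Function of the Sparsity

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how well the sparsest solution of a linear system can be approximated in fixed parameter tractable time. For every computable function $g$, we show that it is W[1]-hard, under deterministic many-one reductions, to distinguish homogeneous systems over $\mathbb F_2$ that have a nonzero solution of weight at most $k$ from those whose nonzero solutions all have weight greater than $g(k)$. Thus $k$-EvenSet has no FPT approximation with a computable ratio depending only on $k$, unless FPT = W[1]. Hardness was previously known for constant ratios. Under randomized reductions we obtain the ratio $n^{1/k^2}$, where $n$ is the number of variables, and hence every computable ratio $n^{o(1)}$.

These results hold over every finite field and for the non-homogeneous problem $k$-VectorSum. We also obtain the ratios $g(k)$ and $n^{o(1)}$ for the shortest and closest vector problems in every finite $\ell_p$ norm. Finally, we show that it is W[1]-hard to learn a $k$-parity with accuracy $1/2+\delta$, even if the hypothesis may be any function of $g(k)$ variables.

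## 1 Introduction

Suppose that a system of linear equations has a nonzero solution with only $k$ nonzero coordinates. How sparse a solution can be found efficiently? For homogeneous systems this is the problem of approximating the minimum distance of a linear code. For non-homogeneous systems it is the problem of approximate decoding, or of learning a sparse parity with a somewhat less sparse hypothesis. In this work we show that no guarantee depending only on $k$ can be achieved in time $f(k)\cdot\mathrm{poly}(n)$, unless FPT = W[1].

The *weight* $\mathrm{wt}(\mathbf x)$ of a vector is its number of nonzero entries. The two problems are the following.

**Definition 1.1.** $k$-VectorSum: the input is $\mathbf M\in\mathbb F_2^{m\times n}$, $\mathbf b\in\mathbb F_2^m$ and a parameter $k$. The question is whether $\mathbf{Mx}=\mathbf b$ has a solution of weight at most $k$.

**Definition 1.2.** $k$-EvenSet: the input is $\mathbf M\in\mathbb F_2^{m\times n}$ and a parameter $k$. The question is whether $\mathbf{Mx}=\mathbf 0$ has a nonzero solution of weight at most $k$.

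*Remark.* Both definitions make sense over any finite field. The first is equivalent to the nearest codeword problem, and the second is the minimum distance problem.

Downey, Fellows, Vardy and Whittle [DFVW99] proved that $k$-VectorSum is W[1]-hard and left $k$-EvenSet open. Bhattacharyya, Gadekar, Ghoshal and Saket [BGGS16] reduced $k$-VectorSum to $O(k^2\log^2 n)$-EvenSet. They also proved that learning $k$-parities by $k$-juntas is W[1]-hard, and gave a conditional lower bound for distinguishing sparsity $k$ from $(1+\delta_0)k$.

Bhattacharyya et al. [BBE+21] then proved that $k$-EvenSet is W[1]-hard to approximate within any constant under randomized reductions. For $k$-VectorSum they obtained a factor polylogarithmic in $k$. Bennett, Cheraghchi, Guruswami and Ribeiro [BCGR24] extended constant-factor hardness to all finite fields and, for the shortest vector problem, to all finite $\ell_p$ norms. After a conditional derandomization by Hirahara and Ogitsuka [HO26], deterministic reductions were found for codes by Guruswami and Ren [GR26], and for codes and lattices by Hirahara, Lin, Liu and Ogitsuka [HLLO26]. These reach every constant factor. Tensoring raises the threshold and the gap to the same power, so it cannot make a small gap overtake the threshold. To our knowledge, W[1]-hardness was not known even for distinguishing weight $k$ from weight $k^2$.

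Other works prove running time lower bounds for constant factors under the Exponential Time Hypothesis (ETH) or its gap version [Man20, LLL24, GLZ26]. A 2019 preprint [GL19] announced an unbounded gap for the nearest codeword problem under ETH, although the later account in [GLZ26] does not list it among the known results. Recent preprints announce that ETH is false (see [HLLO26, §1.3]), and we do not use it.

In the non-parameterized setting, Hair and Sahai [HS26] recently proved that minimum distance is NP-hard to approximate within $n^{1-\varepsilon}$. The weight threshold in their instances grows with the input length, so their theorem does not address a parameter $k$ independent of $n$.

### 1.1 Our Results

#### Gap in the sparsity parameter

**Theorem 1.3 (Main theorem).** *Fix a finite field and a computable function $g$ with $g(k)\ge k$. It is W[1]-hard, under deterministic FPT many-one reductions, to distinguish the following cases of $k$-EvenSet.*

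*YES Case. There is a nonzero solution of weight at most $k$.*

*NO Case. Every nonzero solution has weight greater than $g(k)$.*

*The same holds for $k$-VectorSum.*

With randomness, the gap becomes polynomial in $n$ for each fixed $k$. Call $\eta:\mathbb N\to\mathbb Q_{>0}$ *vanishing* if it is computable, nonincreasing and tends to $0$.

**Theorem 1.4.** *Over every fixed finite field, $k$-EvenSet and $k$-VectorSum on $n$ variables are W[1]-hard to approximate within a factor $n^{1/k^2}$ under randomized FPT reductions. The same holds for the factor $n^{\eta(n)}$, for every vanishing $\eta$.*

#### Hardness of lattice problems

**Theorem 1.5.** *Fix $1\le p<\infty$. Consider the shortest and closest vector problems in the $\ell_p$ norm on integer lattices of rank $n$, parameterized by the distance threshold $k$. For every computable $g$ with $g(k)\ge k$, distinguishing distance at most $k$ from distance greater than $g(k)$ is W[1]-hard under deterministic reductions. For every vanishing $\eta$, approximation within $n^{\eta(n)}$ is W[1]-hard under randomized reductions.*

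#### Hardness of non-proper learning

The next theorem strengthens the junta theorem of [BGGS16], in which the hypothesis depends on at most $k$ variables.

**Theorem 1.6.** *For every constant $\delta>0$ and computable $g$ with $g(k)\ge k$, there is a computable $f$ for which the following is W[1]-hard. Given at most $f(k)\log n$ point-value pairs in $\mathbb F_2^n\times\mathbb F_2$, distinguish:*

*YES Case. A parity of at most $k$ variables agrees with all the pairs.*

*NO Case. Every function of at most $g(k)$ variables agrees with at most a $1/2+\delta$ fraction of the pairs.*

Our reduction maps $r$-Clique to instances with $k=r^{O(r)}$, so it gives no tight running time bound. It also does not reach the factor $n^{\varepsilon}$ for a fixed $\varepsilon>0$, which [HLLO26] asks about for lattices. That question, and the derandomization of Theorem 1.4, remain open.

### 1.2 Our Techniques

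We write the $r$ vertices of a clique as the columns of a matrix. From this matrix we form $k$ *views* of $O(\log n)$ bits each, using $K$ linear combinations of its rows and $K$ of its columns. The linear system has one variable for each possible value of each view. Its equations say that two views induce the same weights on the information they share. A clique gives a solution with one nonzero variable per view.

Suppose that passing to the shared information rarely merges two values in the support of a solution. Then all views have supports of almost the same size, and one value can be followed through the views to recover a clique. Equations of this kind are the super-assignments of Dinur, Kindler, Raz and Safra [DKRS03]. The closest earlier argument is that of Hair and Sahai [HS26], who also compare support sizes under evaluation maps that rarely merge labels, and then follow a uniquely matched label.

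With a bounded number $K$ of linear maps $L_1,\dots,L_K$, merging cannot be avoided on large supports. Take independent vectors $v_c\in\ker L_c$. Every $L_c$ merges their $2^K$ subset sums in pairs. Our new step removes this obstruction without increasing $K$. We color the space $V$ of values so that no small set with many collisions is monochromatic, and we try every choice of one color per view.

This is affordable only with $|V|^{O(1/k)}$ colors, where $k$ is about $r^2K$. The main combinatorial lemma provides the required saving. It shows that a set with many collisions contains a subset that is linearly determined by an $O(1/k)$ fraction of its points. Such subsets are so rare that a random coloring avoids all of them up to polynomial size. A generic polynomial, which we can compute, avoids all of them up to any prescribed constant size.

Several ingredients have earlier counterparts. Lemma 2.3 is a weak form of the subspace design property [GK16]. Restricting a linear code to an evasive subset comes from list decoding [GW13, DL12], and generic polynomials were used for evasive sets in [BS14]. The combinatorial lemma is a bootstrap percolation argument, in the spirit of the small contagious sets of [CFKR15].

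**Organization of the paper.** Section 2 collects the tools. Section 3 constructs the colorings. Section 4 gives the reduction and proves Theorems 1.3 and 1.4. Theorems 1.5 and 1.6 are proved in Sections 5 and 6.

## 2 Preliminaries

### 2.1 Parameterized Complexity

An FPT reduction maps an instance $(I,r)$ to an instance $(I',k)$ in time $f(r)|I|^{O(1)}$, with $k\le f(r)$ for a computable $f$. Our randomized reductions always preserve YES instances, and preserve NO instances with probability at least $2/3$. We reduce from $r$-Clique on simple graphs, which is W[1]-complete [DF99].

### 2.2 Coding Theoretic Tools

The first two results are used only in Section 6.

**Theorem 2.1 (BCH codes [BC60]).** *Given $m\ge2$ and $d$, one can compute in time $\mathrm{poly}(m,d)$ a binary matrix $\mathbf R$ with $m$ columns and $O(d\log m)$ rows such that $\mathbf{Ry}\ne\mathbf 0$ whenever $0<\mathrm{wt}(\mathbf y)\le d$.*

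**Theorem 2.2 (Balanced codes [NN93]).** *Given $d$ and $\beta>0$, one can compute in time $\mathrm{poly}(d,1/\beta)$ a binary matrix $\mathbf W$ with $d$ columns and $d\cdot\mathrm{poly}(1/\beta)$ rows such that $\mathbf{Wy}$ has relative weight in $[1/2-\beta,1/2+\beta]$ for every $\mathbf y\neq\mathbf 0$.*

**Lemma 2.3.** *Given $r,K\ge2$, one can compute a prime $q$ and vectors $\lambda_1,\dots,\lambda_K\in\mathbb F_q^r$ with the following property. For any finite $\mathbb F_q$-vector space $U$, define $L_c:U^r\to U$ by $L_c(v)=\sum_{i=1}^r\lambda_{c,i}v_i$. Then for every nonempty $P\subseteq U^r$, fewer than $r|P|$ of the maps $L_c$ fail to be injective on $P$.*

*Proof.* We may assume that $s=|P|\le K$. First let $U=\mathbb F_q$, and choose the $\lambda_c$ independently and uniformly. Each $L_c$ fails on a fixed $P$ with probability at most $K^2/q$. So at least $rs$ maps fail with probability at most $2^K(K^2/q)^{rs}$.

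By translation we may assume that $0\in P$, which leaves at most $q^{r(s-1)}$ sets of size $s$. The total failure probability is at most $K2^KK^{2rK}q^{-r}$. Take a prime $q>K^2$ for which this is less than $1$, and find suitable vectors by exhaustive search.

For general $U$, apply a random linear functional $U\to\mathbb F_q$ to each of the $r$ entries. It merges two given points of $P$ with probability at most $1/q$, so some functional is injective on $P$. It commutes with every $L_c$. Hence a map that fails on $P$ also fails on the image of $P$ in $\mathbb F_q^r$. ∎

Taking $|P|=2$ shows that two distinct points have the same image under fewer than $2r$ of the maps. In particular, any $2r$ of the vectors $\lambda_c$, with distinct indices, span $\mathbb F_q^r$.

### 2.3 Tables and Pushforwards

Let $A$ be an abelian group. A *table* on a finite set $X$ is a function $\mu:X\to A$. Its *atoms* are the points where it is nonzero, and $|\mu|$ is their number. The *pushforward* of $\mu$ under $\pi:X\to Y$ is
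$$\pi_*\mu(y)=\sum_{x:\,\pi(x)=y}\mu(x).$$
Pushforwards respect composition of maps. We use two immediate facts.

* **(T1)** Every atom of $\pi_*\mu$ has an atom of $\mu$ above it. Hence $|\pi_*\mu|\le|\mu|$, and at most $|\mu|-|\pi_*\mu|$ atoms of $\pi_*\mu$ have more than one atom above them.
* **(T2)** If $x$ is the only atom of $\mu$ in its fiber, then $\pi(x)$ is an atom of $\pi_*\mu$.

## 3 Colorings with Expanding Color Classes

Fix $r\ge2$ and set
$$u=4r^2(512r^6)^{2r},\qquad D=24r^2u,\qquad K=4r^2D,$$
$$\theta=\frac1{4r^2K},\qquad \varepsilon=\frac{2D}{K}=\frac1{2r^2}.$$
Let $q$ and $L_1,\dots,L_K$ be given by Lemma 2.3. For a finite extension $F$ of $\mathbb F_q$, put
$$U=F^{rK},\qquad V=(U^3)^r.$$
The dimension of $V$ over $F$ is $w=3r^2K$, so $\theta w=3/4$. We apply Lemma 2.3 to the maps $L_c:V\to U^3$.

A coloring of $V$ is *$h$-expanding* if the following holds over every abelian group. Whenever a table $\mu$ on $V$ has at most $h$ atoms, all of the same color,
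$$\mathbb E_{c\in[K]}\,|(L_c)_*\mu|\ \ge\ (1-\varepsilon)|\mu|. \tag{1}$$

**Theorem 3.1.**

*(a) From $r$ and $h$ one can compute a finite extension $F_0$ of $\mathbb F_q$ and a polynomial $\varphi\in F_0[X_1,\dots,X_w]$ such that, for every finite extension $F$ of $F_0$, the coloring $\varphi:V\to F$ is $h$-expanding.*

*(b) Suppose that $|V|^\theta\ge8$, and let $C$ be the power of two with $|V|^{4\theta}\le C<2|V|^{4\theta}$. With probability at least $2/3$, a uniformly random coloring of $V$ with $C$ colors is $h$-expanding for $h=\lfloor |V|^{\theta/(2r)}/K\rfloor$.*

*Both colorings use at most $2|V|^{4\theta}$ colors.*

The last assertion holds in (a) because $|F|=|V|^{1/w}$ and $1/w\le4\theta$. We prove the other assertions in the next three subsections.

### 3.1 Sets with Many Collisions

A point $v'$ is a *$c$-partner* of $v$ if $v'\ne v$ and $L_cv'=L_cv$. Two given points are partners for fewer than $2r$ indices $c$.

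**Definition 3.2.** A set $S\subseteq V$ is *generated* if it can be listed as $v_1,\dots,v_s$ so that, for some $1\le t\le\theta s$, every $v_j$ with $j>t$ has a $c$-partner among $v_1,\dots,v_{j-1}$ for at least $2r$ indices $c$. The points $v_1,\dots,v_t$ are its *seeds*.

A generated set has size $s\ge1/\theta>4$. To find generated sets, we first show that a small set cannot supply many partners to many points.

**Lemma 3.3.** *Let $Z\subseteq V$ with $|Z|\le uD/(4r)$. Call a point blocked by $Z$ if it has a $c$-partner in $Z$ for at least $D/2$ indices $c$. Then fewer than $2u$ points are blocked by $Z$.*

*Proof.* Suppose that $Y$ is a set of $2u$ blocked points. Let $I$ be the set of indices $c$ for which $L_c$ is injective on $Y$. By Lemma 2.3, $I$ omits fewer than $2ru$ indices. For $c\in I$, let $n_c\le 2u$ be the number of points of $Y$ with a $c$-partner in $Z$. Then
$$\sum_{c\in I}n_c\ge 2u\,(D/2-2ru).$$

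Form $Z'$ by keeping each point of $Z$ independently with probability $1/(2u)$. For $c\in I$, different points of $Y$ have different $c$-partners. So $L_c$ fails to be injective on $Y\cup Z'$ with probability at least
$$1-\left(1-\tfrac1{2u}\right)^{n_c}\ge \frac{n_c}{4u}.$$
The expected number of maps that fail on $Y\cup Z'$ is therefore at least $D/4-ru$. By Lemma 2.3 it is less than
$$r\,\mathbb E|Y\cup Z'|\le r\left(2u+\frac{|Z|}{2u}\right)\le 2ru+\frac D8 .$$
This gives $D<24ru$, contrary to the choice of $D$. ∎

**Lemma 3.4.** *Let $S\subseteq V$ be nonempty. Suppose that every point of $S$ has a $c$-partner in $S$ for at least $D$ indices $c$. Then $S$ contains a generated set.*

*Proof.* Form $T_0$ by keeping each point of $S$ independently with probability $\theta/2$. For $j=1,2$, obtain $T_j$ from $T_{j-1}$ by adding every point of $S$ that has a $c$-partner in $T_{j-1}$ for at least $2r$ indices $c$. We claim that
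$$\Pr[x\in T_2]\ge 3/4\qquad\text{for every }x\in S. \tag{2}$$

Given (2), we have $\mathbb E[\theta|T_2|-|T_0|]\ge\theta|S|/4>0$. So some outcome has $|T_0|<\theta|T_2|$. In that outcome $T_2$ is nonempty, and hence so is $T_0$. Listing $T_0$, then $T_1\setminus T_0$, then $T_2\setminus T_1$ shows that $T_2$ is generated.

To prove (2), fix $x$. We construct distinct indices $c_1,\dots,c_u$, points $y_1,\dots,y_u\in S$, and pairwise disjoint sets $N_1,\dots,N_u\subseteq S$ such that:

* $y_j$ is a $c_j$-partner of $x$;
* $N_j$ consists of $D/(4r)$ points, which are partners of $y_j$ for $D/(4r)$ distinct indices, one index per point.

The points $y_j$ need not be distinct. At step $j$, let $Z=N_1\cup\dots\cup N_{j-1}$. By Lemma 3.3, fewer than $2u$ points are blocked by $Z$, and these are partners of $x$ for fewer than $4ru$ indices in total. Fewer than $u$ indices have been used. Since $D>4ru+u$, there is an unused index $c_j$ for which $x$ has an unblocked $c_j$-partner $y_j\in S$.

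As $y_j$ is unblocked, it has a partner in $S\setminus Z$ for at least $D/2$ indices. Choose one partner for each of these indices. Each point is chosen fewer than $2r$ times, so at least $D/(4r)$ distinct points are chosen. Let $N_j$ consist of $D/(4r)$ of them. This completes the construction.

Split each $N_j$ into $2r$ groups of size $D/(8r^2)$. The expected number of points of $T_0$ in a group is
$$\frac\theta2\cdot\frac{D}{8r^2}=\frac1{256r^6},$$
so the group meets $T_0$ with probability at least $1/(512r^6)$. Let $\mathcal E_j$ be the event that all $2r$ groups of $N_j$ meet $T_0$. It implies $y_j\in T_1$, and its probability is at least $\rho=(512r^6)^{-2r}$. The events $\mathcal E_j$ are independent because the sets $N_j$ are disjoint.

Now split $[u]$ into $2r$ groups of size $2r/\rho$. With probability at least $1-2re^{-2r}\ge3/4$, each group contains a $j$ for which $\mathcal E_j$ holds. Then $x$ has a partner in $T_1$ for $2r$ distinct indices, so $x\in T_2$. ∎

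**Corollary 3.5.** *A coloring with no monochromatic generated set of size at most $h$ is $h$-expanding.*

*Proof.* Let $S$ be the set of atoms of a table $\mu$ as in (1). By Lemma 3.4, every nonempty subset of $S$ has a point with partners in that subset for fewer than $D$ indices. Remove such points one at a time. Each removal lowers $\sum_c|L_c(S)|$ by at least $K-D$, so
$$\mathbb E_c|L_c(S)|\ge(1-D/K)|S|.$$
At least $2|L_c(S)|-|S|$ fibers of $L_c$ contain exactly one point of $S$. By (T2), each gives an atom of $(L_c)_*\mu$. Averaging over $c$ proves (1). ∎

### 3.2 The Random Coloring

The *pattern* of a generated set records $s$ and $t$ and, for each $j>t$, a list of $2r$ pairs $(c,i)$. In this list the indices $c$ are distinct, $i<j$, and $L_cv_j=L_cv_i$. There are at most $s(Ks)^{2rs}$ patterns of size $s$.

Any $2r$ of the vectors $\lambda_c$ span $\mathbb F_q^r$. So $v_j$ is recovered from the listed values $L_cv_i$ by a matrix over $\mathbb F_q$ that depends only on the pattern. Induction on $j$ gives the following.

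> **(P)** The $F$-coordinates of $v_1,\dots,v_s$ are linear forms over $\mathbb F_q$ in the $tw$ coordinates of the seeds. These forms can be computed from the pattern and do not depend on $F$.

*Proof of Theorem 3.1(b).* By (P), each pattern of size $s$ belongs to at most $|V|^{\theta s}$ generated sets. Since $s>4$, such a set is monochromatic with probability $C^{1-s}\le|V|^{-3\theta s}$. For $s\le h$ we have $(Ks)^{2r}\le|V|^\theta$. Thus a monochromatic generated set of size at most $h$ exists with probability at most
$$\sum_{s\ge1}s\,|V|^{\theta s}\,|V|^{\theta s}\,|V|^{-3\theta s}\le\sum_{s\ge1}s\,8^{-s}<\frac13 .$$
Now apply Corollary 3.5. ∎

### 3.3 The Deterministic Coloring

*Proof of Theorem 3.1(a).* Let $J$ be the set of monomials of degree less than $h$ in $w$ variables. Write $\varphi_\gamma$ for the polynomial with coefficient vector $\gamma=(\gamma_m)_{m\in J}$.

For any $s\le h$ distinct points of $F^w$, the $s\times|J|$ matrix of monomial values has rank $s$. Indeed, for each of the points there is a product of $s-1$ affine functions that vanishes at the other points but not at that one.

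Consider a pattern $\tau$ with $s\le h$, and a set $J_0\subseteq J$ of size $s$. Let $Y$ be a tuple of $tw$ indeterminates for the coordinates of the seeds, and let $v_1(Y),\dots,v_s(Y)$ be given by (P). Put
$$\Delta(Y)=\det\big(m(v_j(Y))\big)_{j\in[s],\,m\in J_0}\in\mathbb F_q[Y].$$
Call $(\tau,J_0)$ *admissible* if $\Delta$ is not the zero polynomial. For an admissible pair, introduce one more indeterminate $\xi$ and consider the equations
$$\varphi_\gamma(v_j(Y))=\xi\qquad(j=1,\dots,s).$$
Cramer's rule solves them for $(\gamma_m)_{m\in J_0}$. It expresses the whole vector $\gamma$ as a tuple $\Psi$ of $|J|$ rational functions over $\mathbb F_q$, with denominator $\Delta$, in $Y$, $\xi$ and $(\gamma_m)_{m\notin J_0}$. The number of these indeterminates is
$$tw+1+|J|-s\ \le\ |J|+1-s/4\ <\ |J| .$$
So the entries of $\Psi$ are algebraically dependent over $\mathbb F_q$. That is, some nonzero polynomial $Q_{\tau,J_0}$ over $\mathbb F_q$ satisfies $Q_{\tau,J_0}(\Psi)=0$ identically. We find one by enumeration.

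Let $Q$ be the product of these polynomials over the finitely many admissible pairs. Choose an extension $F_0$ of $\mathbb F_q$ with $|F_0|>\deg Q$, and find $\gamma\in F_0^J$ with $Q(\gamma)\ne0$. Set $\varphi=\varphi_\gamma$. This computation depends only on $r$ and $h$.

Suppose that, over some finite extension $F$ of $F_0$, the polynomial $\varphi$ is constant on a generated set of size $s\le h$ with pattern $\tau$. The points of the set are distinct, so for some $J_0$ the determinant $\Delta$ is nonzero at its seeds. Then $(\tau,J_0)$ is admissible, and $\gamma$ is the value of $\Psi$ at a point where $\Delta\neq0$. Hence $Q_{\tau,J_0}(\gamma)=0$, a contradiction. Corollary 3.5 completes the proof. ∎

## 4 Parameterized Reduction for Gap $k$-EvenSet

Theorems 1.3 and 1.4 follow from the next theorem, in which one matrix serves for all coefficient groups.

**Theorem 4.1.** *Let $r\ge2$ and $k=K\big(1+\binom r2\big)$. Given a graph $G$ on $n_0$ vertices and an integer $h\geq1$, a deterministic algorithm computes a matrix $\mathbf M\in\{-1,0,1\}^{m\times n}$ in time $f(r,h)\,n_0^{O(1)}$, with $f$ computable. It has $n\ge n_0$ columns, each with at most $k$ nonzero entries, and satisfies the following.*

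*YES Case. If $G$ has an $r$-clique, some $\mathbf x\in\{0,1\}^n$ of weight $k$ satisfies $\mathbf{Mx}=\mathbf 0$ over $\mathbb Z$.*

*NO Case. Otherwise, for every abelian group $A$, every nonzero $\mathbf x\in A^n$ with $\mathbf{Mx}=\mathbf 0$ has weight greater than $h$.*

*There is also a randomized algorithm running in time $f(r)\,n_0^{O(1)}$. For it, the YES conclusion always holds, and the NO conclusion holds with probability at least $2/3$ with $kn^{1/k^2}$ in place of $h$.*

### 4.1 Construction

In the deterministic case, take $F_0$ and the coloring from Theorem 3.1(a). In the randomized case, take $F_0=\mathbb F_q$ and use Theorem 3.1(b). In that case we first add isolated vertices to $G$, so that $n_0$ exceeds a computable function of $r$ specified below.

Let $F$ be the smallest extension of $F_0$ with $|U^r|=|F|^{r^2K}\ge n_0$. Then
$$n_0^3\le|V|\le|F_0|^w\,n_0^3 .$$
Identify the vertices of $G$ with distinct elements of $U^r$.

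**Views.** There are $k$ views, of two kinds.

* For each $a\in[K]$ there is a *row view*. Its values are all $y=(y_1,\dots,y_r)\in U^r$.
* For each $b\in[K]$ and each pair $e=\{i<j\}\subseteq[r]$ there is a *column view*. Its values are the triples $(z,x_i,x_j)\in(U^r)^3$ in which $x_i$ and $x_j$ are adjacent vertices of $G$.

We regard a triple as a point of $V=(U^3)^r$ by grouping corresponding entries, so that
$$L_a(z,x_i,x_j)=(L_az,\,L_ax_i,\,L_ax_j).$$
We regard a row value $y$ as the point $(y,0,0)$ of $V$. Every value thus has a color.

**Variables.** Let $\chi$ assign one color to each view. The system $\mathbf M_\chi$ has one variable for each view and each value of that view having the assigned color. An assignment to the variables is therefore a collection of tables $\mu_a$ and $\mu_{b,e}$, each with monochromatic support.

**Row-column constraints.** For all $a$, $b$ and $e=\{i<j\}$, let $\pi_{b,e}(y)=(L_by,\,y_i,\,y_j)$. We require the following equality of tables on $U^3$:
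$$(\pi_{b,e})_*\mu_a=(L_a)_*\mu_{b,e}. \tag{3}$$

**Column-column constraints.** For all $b$ and all pairs $e\ne e'$, let $\sigma_{e,e'}$ be the map that retains $z$ and, if $e\cap e'=\{i\}$, also retains $x_i$. We require
$$(\sigma_{e,e'})_*\mu_{b,e}=(\sigma_{e,e'})_*\mu_{b,e'}. \tag{4}$$

These are homogeneous equations with coefficients $0$ and $\pm1$. A variable occurs in one equation for each view with which its own view is compared. So it occurs in at most $k$ equations.

**The matrix.** Let $\mathbf M$ be the block diagonal matrix with one block $\mathbf M_\chi$ for every $\chi$, with zero rows deleted. Since $k\le r^2K=1/(4\theta)$, the number of blocks is at most $(2|V|^{4\theta})^k\le2^k|V|$. Every row value occurs in some block. Hence
$$n_0\le n\le k2^k|V|^2 .$$
The field $F$, the coloring and the matrix can all be computed within the stated time.

In the randomized case, the coloring is $h$-expanding with probability at least $2/3$, where $h=\lfloor|V|^{1/(8r^3K)}/K\rfloor$. Since $k\ge K\ge32r^3$, we have $2/k^2\le1/(16r^3K)$. So $|V|^\theta\ge8$ and $h\ge kn^{1/k^2}$ both hold once $n_0$ exceeds a computable function of $r$. This is the padding used above.

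### 4.2 YES Case

Let $x_1,\dots,x_r\in U^r$ form a clique. Define
$$y^{a}=(L_ax_1,\dots,L_ax_r),\qquad z^{b}=\sum_{l=1}^r\lambda_{b,l}\,x_l .$$
Give row view $a$ the value $y^a$, and column view $(b,\{i<j\})$ the value $(z^b,x_i,x_j)$. Let $\chi$ record the colors of these $k$ values. Set the corresponding variables of block $\chi$ to $1$, and all other variables to $0$.

By linearity $L_by^a=L_az^b$, and by definition $y^a_i=L_ax_i$. So (3) holds. Constraint (4) holds because the column views with the same $b$ use the same $z^b$ and the same vertices. This is a solution of weight $k$.

### 4.3 NO Case

Assume that the coloring is $h$-expanding and that $\mathbf{Mx}=\mathbf 0$ has a nonzero solution of weight at most $h$ over some abelian group. We show that $G$ has an $r$-clique.

Restrict the solution to a block on which it is nonzero. Inequality (1) applies to each of the resulting tables. Put $\alpha=\mathbb E_a|\mu_a|$. By (1), (3) and (T1), every column view satisfies
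$$(1-\varepsilon)|\mu_{b,e}|\ \le\ \mathbb E_a|(L_a)_*\mu_{b,e}|\ =\ \mathbb E_a|(\pi_{b,e})_*\mu_a|\ \le\ \alpha. \tag{5}$$
In particular $\alpha>0$, since otherwise all the tables would vanish.

Let $\zeta_b$ be the pushforward of $\mu_{b,e}$ to the coordinate $z$. By (4), it does not depend on $e$. Pushing (3) forward to the first coordinate gives $(L_b)_*\mu_a=(L_a)_*\zeta_b$. Applying (1) to the row views and then using (T1), we get
$$(1-\varepsilon)\alpha\ \le\ \mathbb E_{a,b}|(L_b)_*\mu_a|\ =\ \mathbb E_{a,b}|(L_a)_*\zeta_b|\ \le\ \mathbb E_b|\zeta_b| .$$
Fix $b$ with $|\zeta_b|\ge(1-\varepsilon)\alpha>0$. By (5) and $\varepsilon\le1/8$, for every $e$,
$$|\mu_{b,e}|\le(1-\varepsilon)^{-2}|\zeta_b|\le(1+3\varepsilon)|\zeta_b| .$$

By (T1), for each $e$, at most $3\varepsilon|\zeta_b|$ atoms of $\zeta_b$ have more than one atom of $\mu_{b,e}$ above them. Since $3\varepsilon\binom r2<1$, some atom $z$ of $\zeta_b$ has exactly one atom above it in every table $\mu_{b,e}$. For $e=\{i<j\}$, write this atom as $(z,x^e_i,x^e_j)$.

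Suppose that $e\cap e'=\{i\}$. By (T1) and (T2), the left side of (4) has exactly one atom with first coordinate $z$, namely $(z,x_i^e)$. Likewise the only such atom on the right side is $(z,x_i^{e'})$. So $x_i^e=x_i^{e'}$.

Thus $x_i=x_i^e$ does not depend on $e$. For every $i<j$, the triple $(z,x_i,x_j)$ is a value of a column view, so $x_i$ and $x_j$ are adjacent. As $G$ has no loops, $x_1,\dots,x_r$ form an $r$-clique. This proves Theorem 4.1. ∎

### 4.4 Proofs of Theorems 1.3 and 1.4

For $k$-EvenSet, apply Theorem 4.1 with $h=g(k)$ and read $\mathbf M$ over the given field. The parameter $k$ depends only on $r$, so this is an FPT reduction. The randomized version gives the factor $n^{1/k^2}$.

For a vanishing $\eta$, first pad $G$ with isolated vertices until $\eta(n_0)\le1/k^2$. The amount of padding is bounded by a computable function of $r$. Since $n\ge n_0$, we then have $n^{\eta(n)}\le n^{1/k^2}$.

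For $k$-VectorSum, append one equation: the variables of row view $a=1$, summed over all blocks, must add up to $1$. Call the resulting system
$$\mathbf M'\mathbf x=\mathbf b. \tag{6}$$
The solution of Section 4.2 satisfies (6). Conversely, every solution of (6) is a nonzero solution of $\mathbf{Mx}=\mathbf 0$. So the same gaps hold. ∎

## 5 Hardness of the Shortest and Closest Vector Problems

*Proof of Theorem 1.5.* Apply Theorem 4.1 with $A=\mathbb Z$. Let $H$ be its NO threshold, and let $B>H$ be an integer. Consider the rank-$n$ lattice
$$\Lambda=\{(\mathbf x,\,B\mathbf{Mx}):\mathbf x\in\mathbb Z^n\}.$$
In the YES case it has a nonzero vector of norm $k^{1/p}\le k$.

In the NO case, let $\mathbf x\ne\mathbf 0$. If $\mathbf{Mx}\ne\mathbf 0$, the corresponding vector has norm at least $B$. Otherwise $\mathrm{wt}(\mathbf x)>H$. In both cases the norm exceeds $H^{1/p}$.

For the deterministic statement, take $H=g(k)^{\lceil p\rceil}$. For the randomized statement, $H^{1/p}\ge n^{2\kappa}$, where $\kappa=1/(2\lceil p\rceil k^2)$. Pad $G$ until $\eta(n_0)\le\kappa$ and $n_0^{\kappa}\ge k$. Then $H^{1/p}\ge kn^{\eta(n)}$.

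For the closest vector problem, use $\mathbf M'$ from (6) and the target $(\mathbf 0,B\mathbf b)$. The difference between a lattice vector and the target is $(\mathbf x,B(\mathbf M'\mathbf x-\mathbf b))$, and the same estimates apply. ∎

## 6 Hardness of Learning $k$-Parities using $g(k)$-Juntas

The passage from linear systems to juntas, through balanced codes and Fourier expansion, follows [BGGS16, §5].

*Proof of Theorem 1.6.* Take the system (6) over $\mathbb F_2$ with $h=g(k)$. It has at most $kn+1$ rows, and each column has at most $k+1$ nonzero entries. So whenever $\mathrm{wt}(\mathbf x)\le h$, the vector $\mathbf M'\mathbf x+\mathbf b$ has weight at most $d=h(k+1)+1$.

Take $\mathbf R$ from Theorem 2.1 for this $d$, and $\mathbf W$ from Theorem 2.2 with $\beta=\delta2^{-h}$. The point-value pairs $(\mathbf z,v)$ are the rows of the system
$$\mathbf{WRM}'\mathbf x=\mathbf{WRb}.$$
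There are at most $f(k)\log n$ of them, for a computable $f$. In the YES case, the solution of (6) is a parity of $k$ variables that agrees with every pair.

In the NO case, let $\mathrm{wt}(\mathbf x)\le h$, allowing $\mathbf x=\mathbf 0$. Then $\mathbf M'\mathbf x+\mathbf b$ is nonzero and has weight at most $d$, so its image under $\mathbf R$ is nonzero. By the choice of $\mathbf W$,
$$\big|\mathbb E_{(\mathbf z,v)}(-1)^{\langle\mathbf x,\mathbf z\rangle+v}\big|\le2\beta .$$
Let $\psi:\mathbb F_2^n\to\mathbb F_2$ depend on at most $h$ variables. The Fourier expansion of $(-1)^\psi$ has at most $2^h$ terms. Each is a character of weight at most $h$, with a coefficient of absolute value at most $1$. Therefore
$$\big|\mathbb E_{(\mathbf z,v)}(-1)^{\psi(\mathbf z)+v}\big|\le2^h\cdot2\beta=2\delta,$$
and $\psi$ agrees with at most a $1/2+\delta$ fraction of the pairs. ∎

## References

* **[BBE+21]** A. Bhattacharyya, É. Bonnet, L. Egri, S. Ghoshal, Karthik C. S., B. Lin, P. Manurangsi, D. Marx. Parameterized intractability of Even Set and Shortest Vector Problem. *J. ACM*, 2021.
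* **[BC60]** R. C. Bose, D. K. Ray-Chaudhuri. On a class of error correcting binary group codes. *Information and Control*, 1960.
* **[BCGR24]** H. Bennett, M. Cheraghchi, V. Guruswami, J. Ribeiro. Parameterized inapproximability of the minimum distance problem over all fields and the shortest vector problem in all $\ell_p$ norms. *SIAM J. Comput.*, 2024.
* **[BGGS16]** A. Bhattacharyya, A. Gadekar, S. Ghoshal, R. Saket. On the hardness of learning sparse parities. ESA 2016; arXiv:1511.08270.
* **[BS14]** A. Ben-Aroya, I. Shinkar. A note on subspace evasive sets. *Chicago J. Theoret. Comput. Sci.*, 2014.
* **[CFKR15]** A. Coja-Oghlan, U. Feige, M. Krivelevich, D. Reichman. Contagious sets in expanders. SODA 2015.
* **[DF99]** R. Downey, M. Fellows. *Parameterized Complexity*. Springer, 1999.
* **[DFVW99]** R. Downey, M. Fellows, A. Vardy, G. Whittle. The parametrized complexity of some fundamental problems in coding theory. *SIAM J. Comput.*, 1999.
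* **[DKRS03]** I. Dinur, G. Kindler, R. Raz, S. Safra. Approximating CVP to within almost-polynomial factors is NP-hard. *Combinatorica*, 2003.
* **[DL12]** Z. Dvir, S. Lovett. Subspace evasive sets. STOC 2012.
* **[GK16]** V. Guruswami, S. Kopparty. Explicit subspace designs. *Combinatorica*, 2016.
* **[GL19]** V. Guruswami, P. Lin. Parameterized inapproximability of Exact Cover and Nearest Codeword. arXiv:1905.06503.
* **[GLZ26]** R. Gupta, B. Lin, X. Zheng. Tight lower bound for approximating parametrized maximum likelihood decoding under ETH. arXiv:2605.08797.
* **[GR26]** V. Guruswami, X. Ren. ECCC report, 2026, as described in [HLLO26].
* **[GW13]** V. Guruswami, C. Wang. Linear-algebraic list decoding for variants of Reed–Solomon codes. *IEEE Trans. Inf. Theory*, 2013.
* **[HLLO26]** S. Hirahara, B. Lin, Y. Liu, K. Ogitsuka. Deterministic parameterized inapproximability of the shortest vector and minimum distance problems. arXiv:2611.26273.
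* **[HO26]** S. Hirahara, K. Ogitsuka. One-sided-error parameterized reductions for the minimum distance and shortest vector problems. arXiv:2608.14305.
* **[HS26]** I. M. Hair, A. Sahai. Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more. arXiv:2612.12869.
* **[LLL24]** S. Li, B. Lin, Y. Liu. Improved lower bounds for approximating parameterized nearest codeword and related problems under ETH. arXiv:2402.09825.
* **[Man20]** P. Manurangsi. Tight running time lower bounds for strong inapproximability of maximum $k$-coverage, unique set cover and related problems. SODA 2020.
* **[NN93]** J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. *SIAM J. Comput.*, 1993.
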